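\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\D}{\mathcal D}
\newcommand{\C}{\mathcal C}
\newcommand{\F}{\mathcal F}
\newcommand{\T}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\osc}{\operatorname{osc}}

\begin{document}

\title[Multifractal analysis under all smooth sections and projections]{Multifractal analysis of branching random walks and multiplicative chaos under all smooth sections and projections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how the multifractal structure of a vector valued branching random walk indexed by the $b$-adic cubes of $[0,1]^d$, or of a log-correlated Gaussian field, is seen along submanifolds and through maps of lower rank. Outside a single negligible event, every submanifold of class $C^{1+}$ meets every level set of the averages in the dimension predicted by large deviations, and every $C^{1+}$ submersion either maps a level set over its whole open range or preserves the dimension of all its subsets. The statement on submanifolds is false in class $C^1$. We then compute the complete Hausdorff and packing spectra of the image of the associated Mandelbrot measure or Gaussian multiplicative chaos, simultaneously for all $C^\infty$ submersions. These spectra depend on the map only through its rank. In an explicit range of parameters, which is $2-\sqrt2<\gamma<\sqrt2$ for the planar Liouville measure, they are discontinuous, and the multifractal formalism fails for every such map.
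\end{abstract}

\maketitle

\section{Introduction and main results}

Let $b\ge2$, $d\ge2$ and $p\ge1$ be integers, and let $\D_n$ be the partition of $\C=[0,1)^d$ into half-open $b$-adic cubes of side $b^{-n}$. Consider a sequence $X=(X_j)_{j\ge1}$ of independent random functions from $\C$ to $\R^p$, with $X_j$ continuous on each cube of $\D_j$. Set $S_0=0$ and $S_n=X_1+\dots+X_n$. We assume throughout that:
\begin{itemize}
\item[(A1)] the law of $X_j(x)$ depends neither on $j$ nor on $x$, and
\[
\Lambda(q)=\log_b\E\, b^{\langle q|X_1(x)\rangle}<\infty\qquad(q\in\R^p);
\]
\item[(A2)] there is an integer $R_0$ such that, for each $j$, the restrictions of $X_j$ to Borel sets at mutual distances at least $R_0b^{-j}$ are independent;
\item[(A3)] $\sup_n\max_{Q\in\D_n}\E\, b^{\lambda\osc_QS_n}<\infty$ for all $\lambda>0$, where $\osc_QS_n=\sup_{x,x'\in Q}|S_n(x)-S_n(x')|$.
\end{itemize}
These assumptions cover the two following models.

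\smallskip\noindent
(i) \emph{Branching random walks.} The function $X_j$ takes a constant value $X_Q$ on each $Q\in\D_j$. The $X_Q$ have a common law with finite exponential moments, and distinct families of siblings are independent. Siblings may depend on each other.

\smallskip\noindent
(ii) \emph{Log-correlated fields.} Let $\kappa$ be a smooth radial positive definite function supported in the unit ball, with $\kappa(0)=1$. Let $\Gamma_j$ be independent centred Gaussian fields with covariances $\int_{(j-1)\log b}^{j\log b}\kappa(e^u(x-x'))\,{\rm d}u$, and let $X_j$ be a fixed affine function of $\Gamma_j$. Here (A3) follows from the Dudley and Borell inequalities, because the variance of $S_n(x)-S_n(x')$ is $O(b^{2n}|x-x'|^2)$.

\smallskip
Define the rate function and the level sets
\[
I(a)=\sup_{q\in\R^p}\big(\langle q|a\rangle-\Lambda(q)\big),\qquad
E(X,a)=\Big\{x\in\C:\lim_{n\to\infty}\frac{S_n(x)}n=a\Big\}.
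\]
We write $\dim_H$ and $\dim_P$ for Hausdorff and packing dimension, and give the empty set dimension $-\infty$. For the $b^d$-ary tree with metric $b^{-|s\wedge t|}$, a theorem of Attia and Barral reads as follows.

\medskip\noindent
\textbf{Theorem A (\cite[Theorem 1.1]{AB1}).} \emph{In model} (i), \emph{with identically distributed families of siblings, almost surely, for every $a\in\R^p$, the set of branches along which $S_n/n\to a$ has Hausdorff dimension $d-I(a)$ if $I(a)\le d$, and is empty otherwise.}
\medskip

In \cite{AB2} they determine how this spectrum changes under a family of random ultrametrics, and refine it by Erd\"os-R\'enyi laws. For Gaussian counterparts of Theorem~A, see \cite{HMP,Bert}. All these geometries keep distinct branches apart. Our concern is what remains of the multifractal analysis when one observes only a thin part of the cube, or a projection in which exponentially many branches are superposed. This leads to two questions.

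\smallskip\noindent
\textbf{(Q1)} What is the spectrum along a submanifold, or through a map, which may be chosen after seeing the walk?

For fractal percolation and related martingales, there are results valid for all lines, or for all members of a parametrised family such as the algebraic curves of bounded degree \cite{RS,PR,SS}. They concern a single random set or measure, whose density obeys a deterministic growth bound. Here we have a continuum of level sets, and we want all submanifolds.

\smallskip\noindent
\textbf{(Q2)} What is the multifractal spectrum of the image of the associated Mandelbrot measure or multiplicative chaos?

The method of Barral and Bhouri \cite{BB} treats almost every direction, for a restricted range of exponents, when the dimension of the measure does not exceed that of the target. Barral and Feng \cite{BF} treat the two coordinate projections of general planar Mandelbrot measures, for the increasing part of the spectrum and one exponent at a time. They note the difficulty of saying anything about multifractality in other directions when the projection is absolutely continuous. Falconer and Jin prove exact dimensionality of projections \cite{FJ1}, and show that all orthogonal projections of the Liouville measure on a rotund domain have H\"older densities when $\gamma<0.28$ \cite{FJ2}.

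\smallskip
We begin with (Q1). Class $C^{1+}$ means class $C^1$ with a locally H\"older continuous derivative, of any positive exponent. A \emph{submersion} is a map $F$ from a neighbourhood of $[0,1]^d$ to $\R^k$, $1\le k<d$, whose differential has rank $k$ on $[0,1]^d$. We regard it as a map on $\C$, and put $V_F=F((0,1)^d)$, an open subset of $\R^k$.

\begin{theorem}\label{sections}
With probability 1, for all $1\le\ell\le d$, all non-empty $C^{1+}$ submanifolds $\Sigma\subset(0,1)^d$ of dimension $\ell$, and all $a\in\R^p$ with $I(a)\le\ell$,
\[
\dim_H\big(E(X,a)\cap\Sigma\big)=\dim_P\big(E(X,a)\cap\Sigma\big)=\ell-I(a).
\]
If $I(a)>\ell$, then $\dim_P(E(X,a)\cap\Sigma)\le0$, and if $I(a)>d$, then $E(X,a)=\emptyset$.
\end{theorem}

\begin{theorem}\label{images}
With probability 1, for all $C^{1+}$ submersions $F$ with values in $\R^k$ and all $a\in\R^p$:
\begin{enumerate}
\item if $d-I(a)\ge k$, then $F(E(X,a))\supset V_F$;
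\item if $d-I(a)\le k$, then $\dim_HF(B)=\dim_HB$ for every $B\subset E(X,a)$.
\end{enumerate}
\end{theorem}

The H\"older condition cannot be dropped from Theorem~\ref{sections}. Let $\bar a=\E X_1(x)$, so that $I(\bar a)=0$.

\begin{proposition}\label{sharp}
Let $1\le\ell<d$, $\lambda\in(0,1)$ and $a=\lambda\bar a+(1-\lambda)a'$, where $I(a')<d$. With probability 1, there is a $C^1$ submanifold $\Sigma\subset(0,1)^d$ of dimension $\ell$ such that $\dim_H(E(X,a)\cap\Sigma)\ge\lambda\ell$.
\end{proposition}

Indeed, if $\ell<I(a')<d$ and $\lambda$ is small, then $I(a)>\ell$, so the intersection would have dimension at most $0$ in class $C^{1+}$.

\smallskip
We turn to (Q2). Take $p=1$, set $\tau(q)=d(q-1)-\Lambda(q)$, and assume that
\begin{equation}\label{nondeg}
\Lambda(1)=0\quad\text{and}\quad D:=\tau'(1)>0.
\end{equation}
The martingale $b^{S_n(x)}{\rm d}x$ converges weakly, almost surely, to a non-zero measure $\mu$. This is a Mandelbrot measure in model (i) \cite{KP}, and a Gaussian multiplicative chaos in model (ii) \cite{K}. Put
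\[
\tau^*(\alpha)=\inf_{q\in\R}\big(q\alpha-\tau(q)\big)=d-I(d-\alpha),\qquad \alpha_{\min}=\min\{\alpha:\tau^*(\alpha)\ge0\}.
\]
For $1\le k<d$ define
\begin{equation}\label{fk}
\alpha_k=\max_{0<q\le1}\frac{\tau(q)+k}{q},\qquad
f_k(\alpha)=\begin{cases}\tau^*(\alpha)&\text{if }\alpha_{\min}\le\alpha<\alpha_k,\\ k&\text{if }\alpha=\alpha_k,\\ -\infty&\text{otherwise.}\end{cases}
\end{equation}
By concavity, $\alpha_k=k$ if $D\ge k$, and $\alpha_k>k$ otherwise.

Given a submersion $F$, let $\underline d_F(y)$ and $\overline d_F(y)$ be the lower and upper limits of $\log F_*\mu(B(y,r))/\log r$ as $r\to0$. The measure $F_*\mu$ is carried by $V_F$, and we set
\[
\underline E_F(\alpha)=\{y\in V_F:\underline d_F(y)=\alpha\},\qquad
E_F(\alpha)=\{y\in\underline E_F(\alpha):\overline d_F(y)=\alpha\}.
\]
Finally, let
\[
N_n(y)=\max\big\{\mu(Q):Q\in\D_n,\ F(Q)\cap B(y,b^{-n})\ne\emptyset\big\}\qquad(\max\emptyset=0)
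\]
be the mass of the heaviest cube of generation $n$ along the fibre over $y$. The following is our main result.

\begin{theorem}\label{spectrum}
Assume \eqref{nondeg}. With probability 1, the following holds for all $1\le k<d$ and all $C^\infty$ submersions $F$ with values in $\R^k$.
\begin{enumerate}
\item For every $y\in V_F$,
\[
\overline d_F(y)\le\alpha_k\quad\text{and}\quad
\underline d_F(y)=\min\Big(\alpha_k,\ \liminf_{n\to\infty}\frac{-\log_bN_n(y)}{n}\Big).
\]
\item For every $\alpha\in\R$,
\[
\dim_HE_F(\alpha)=\dim_PE_F(\alpha)=\dim_H\underline E_F(\alpha)=f_k(\alpha).
\]
Moreover, $E_F(\alpha_k)$ has full Lebesgue measure in $V_F$.
\end{enumerate}
\end{theorem}

For $q\ge0$, the $L^q$-spectrum of $F_*\mu$ is
\begin{equation}\label{Lq}
\tau_F(q)=\lim_{n\to\infty}-\frac1n\log_b\sum_BF_*\mu(B)^q,
\end{equation}
where $B$ runs over the $b$-adic cubes of $\R^k$ of generation $n$ with positive mass. The multifractal formalism holds at $\alpha\le\alpha_k$ if $\dim_HE_F(\alpha)=\inf_{q\ge0}(q\alpha-\tau_F(q))$.

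\begin{corollary}\label{formalism}
Assume \eqref{nondeg}. With probability 1, for all $C^\infty$ submersions $F$ with values in $\R^k$ and all $q\ge0$, the limit \eqref{Lq} exists and equals $\inf_\alpha(q\alpha-f_k(\alpha))$. If
\begin{equation}\label{gap}
\alpha_{\min}<k<D,
\end{equation}
then $f_k$ jumps at $k$, and the formalism fails at all $\alpha<k$ close enough to $k$. In every other case it holds at all $\alpha\le\alpha_k$.
\end{corollary}

\noindent\textbf{Some examples.} Take $d=2$ and $k=1$.

\smallskip\noindent
(1) If $X_j=\Gamma_j/\log b$ in model (ii), then $I(a)=a^2/2$ and $E(X,a)$ is the set of $a$-thick points. Almost surely, every $C^{1+}$ curve meets it in dimension $1-a^2/2$, for all $|a|\le\sqrt2$. For each $\sqrt2<|a|<2$, some $C^1$ curve meets it in positive dimension, but no $C^{1+}$ curve does.

\smallskip\noindent
(2) Let $\mu$ be the Liouville measure or the lognormal cascade with parameter $\gamma\in(0,2)$, so that $\Lambda(q)=\gamma^2(q^2-q)/2$. Then
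\[
\tau^*(\alpha)=2-\frac{(2+\gamma^2/2-\alpha)^2}{2\gamma^2},\qquad \alpha_{\min}=\frac{(2-\gamma)^2}2,\qquad D=2-\frac{\gamma^2}2.
\]
Let $F$ be any orthogonal projection, the distance to any point outside the closed square, or any other $C^\infty$ submersion. There are three regimes.
\begin{itemize}
\item If $\gamma\le2-\sqrt2$, the local dimension of $F_*\mu$ is $1$ at every point of $V_F$.
\item If $2-\sqrt2<\gamma<\sqrt2$, the spectrum equals $\tau^*$ on $[\alpha_{\min},1)$. At $\alpha=1$ it jumps from $1-\frac12(\frac1\gamma-\frac\gamma2)^2$ to $1$.
\item If $\gamma\ge\sqrt2$, it equals $\tau^*$ on $[\alpha_{\min},1+\frac12(\gamma-\sqrt2)^2]$, and the other level sets are empty.
\end{itemize}

\begin{remark}
(1) For coordinate projections of the lognormal cascade, Corollary~\ref{formalism} agrees with the $L^q$-spectrum computed in \cite{BF}. When $1<\gamma<\sqrt2$, this spectrum has a first order phase transition at $q=2/\gamma^2$, and the formalism is asserted in \cite{BF} (we refer to the arXiv version) on a range containing the corresponding interval $(\gamma^2/2,1)$. That open interval has to be excluded. On it the Legendre transform equals $1-2(1-\alpha)/\gamma^2$, and $f_1(\alpha)$ is smaller by $(\alpha-\gamma^2/2)^2/(2\gamma^2)$. Replacing balls by $b$-adic intervals, as in \cite{BF}, does not affect our upper bound \eqref{upperdim}. The discrepancy has a simple explanation. The Legendre transform counts columns which cross a very heavy square at an early generation and are typical afterwards. A point which lies in such columns infinitely often has a smaller lower local dimension.

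\smallskip\noindent
(2) Combining concentration along one tube with a union bound over a net is the scheme of \cite{PR,SS}. Linearising a map in small cubes is used in \cite{HS}, and our Cantor constructions follow the concatenation method of \cite{FLW,AB1,AB2}. The key point here is Proposition~\ref{uppertube}. If one tilts the walk and discards the trajectories that cross a line of the critical slope, what remains in a tube is controlled with doubly exponentially small failure probability, at every height of that line. Thus a tube can be heavy only because it contains one heavy cube.
\end{remark}

Sections~\ref{prelim} and~\ref{tubes} contain the probabilistic estimates. Theorems~\ref{sections} and~\ref{images} are deduced from them in Section~\ref{pf12}, and Proposition~\ref{sharp} in Section~\ref{pfsharp}. Sections~\ref{pf3} and~\ref{pfcor} establish Theorem~\ref{spectrum} and its corollary. Section~\ref{relax} discusses the assumptions.

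\section{Two preliminary lemmas}\label{prelim}

Let $\F_n=\sigma(X_1,\dots,X_n)$ and $R=(R_0+1)^d$. Give two cubes of $\D_j$ the same \emph{colour} if they differ by a vector of $(R_0+1)b^{-j}\Z^d$. There are at most $R$ colours. By (A2), as $P$ runs over the cubes of $\D_j$ of one colour, the families $(X_i|_P)_{i\ge j}$ are independent.

Call \emph{$\Delta$-sum} a finite sum of $[0,\Delta]$-valued random variables that can be split into $R$ groups, each made of independent variables.

\begin{lemma}\label{conc}
\begin{enumerate}
\item If $M$ is a $\Delta$-sum, then $\PP(M<\frac12\E M)\le\exp(-\E M/(8R\Delta))$.
\item Let $(M_j)_{m\le j\le n}$ be a non-negative supermartingale with $M_m$ deterministic. Suppose that, conditionally on the past, $M_j$ is a $\Delta_j$-sum for $m<j\le n$, with $\Delta_j$ deterministic. If $\Delta=\sum_j\Delta_j$, then for $t>0$,
\[
\PP(M_n\ge2M_m+t)\le\exp\big(-t/(2R\Delta)\big).
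\]
\end{enumerate}
\end{lemma}

\begin{proof}
For $\xi\in[0,\Delta]$ and $u\in\R$ one has $e^{u\xi/\Delta}\le1+(e^u-1)\xi/\Delta$. Use independence inside the groups and, as in \cite{J}, H\"older's inequality between them. For a $\Delta$-sum $M$ this gives
\begin{equation}\label{laplace}
\E\exp\Big(\frac{uM}{R\Delta}\Big)\le\exp\Big((e^u-1)\frac{\E M}{R\Delta}\Big).
\end{equation}
Point (1) follows from Markov's inequality with $u=-1$. For (2), define $\lambda_j$ by $\lambda_j^{-1}=R(\Delta+\sum_{m<i\le j}\Delta_i)$, and apply \eqref{laplace} conditionally with $u=R\Delta_j\lambda_j<1$. Since $e^u-1\le u/(1-u)=R\Delta_j\lambda_{j-1}$, the sequence $e^{\lambda_jM_j}$ is a supermartingale. We conclude by Markov's inequality, as $\lambda_m=2\lambda_n=1/(R\Delta)$.
\end{proof}

\begin{lemma}\label{reg}
\begin{enumerate}
\item For $q\in\R^p$ and $\delta>0$ there is $C$ such that, for all $m\le n$ and $Q\in\D_n$,
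\[
\E\sup_Qb^{\langle q|S_n-S_m\rangle}\le Cb^{(n-m)(\Lambda(q)+\delta)}.
\]
\item Almost surely, $\max_{j\le n}\max_{Q\in\D_j}\osc_QS_j=o(n)$.
\item For each $\eps>0$ there is $\delta>0$ such that, almost surely, for $n$ large, $\sup_\C|S_{m'}-S_m|\le\eps n$ whenever $m\le m'\le n$ and $m'-m\le\delta n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Fix $x\in Q$ and let $P\in\D_m$ contain $Q$. On $Q$, the exponent is at most $\langle q|S_n(x)-S_m(x)\rangle+|q|(\osc_QS_n+\osc_PS_m)$. Apply H\"older's inequality with an exponent close to $1$ on the first factor, and use (A3) and the continuity of $\Lambda$.

(2) By (A3), $\PP(\max_{Q\in\D_n}\osc_QS_n>\eps n)=O(b^{nd-\lambda\eps n})$ for every $\lambda$.

(3) Consider the $2p$ vectors $q$ of norm $(d+2)\sqrt p/\eps$ on the coordinate axes, and take $\delta$ with $\delta(|\Lambda(q)|+1)\le1$ for all of them. By (1), the inequality fails for a given pair $(m,m')$ with probability $O(b^{nd}b^nb^{-(d+2)n})$. Sum over $m,m',n$ and apply the Borel--Cantelli lemma.
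\end{proof}

\section{Simultaneous estimates along tubes}\label{tubes}

Let $0\le m\le n$, $1\le\ell\le d$ and $A\ge1$. An \emph{$(m,n,\ell,A)$-tube} is a set $T$ of cubes of $\D_n$, all contained in one cube of $\D_m$, such that for $m\le j\le n$ each cube of $\D_j$ contains at most $Ab^{(n-j)\ell}$ elements of $T$. We regard $m$ as part of the data of $T$. Let $\eta_T$ be the measure which gives each cube of $T$ the mass $b^{-(n-m)\ell}$, spread uniformly. Then
\begin{equation}\label{frostman}
\eta_T(P)\le Ab^{-(j-m)\ell}\qquad(P\in\D_j,\ m\le j\le n).
\end{equation}

\subsection{The upper estimate}
Fix $q\in\R^p$ and set
\[
\Pi_{m,j}=b^{\langle q|S_j-S_m\rangle-(j-m)\Lambda(q)}.
\]
For each $n$ and $Q\in\D_n$, let $Z_Q\ge0$ be a function of $(X_j|_Q)_{j>n}$ with $\E Z_Q\le1$. Given an $(m,n,\ell,A)$-tube $T$ and $Q\in T$, put $w_Q=Z_Q\int_Q\Pi_{m,n}\,{\rm d}\eta_T$. Say that $Q$ is \emph{$\theta$-light} if
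\[
w_Q\le\theta\quad\text{and}\quad\Pi_{m,j}\le\theta b^{(j-m)\ell}\ \text{ on $Q$, for all $m<j\le n$.}
\]

\begin{proposition}\label{uppertube}
Fix $\eps>0$, $\ell$ and $A$. For each $n$, let $\T_n$ be a deterministic family of $(m,n,\ell,A)$-tubes, where $m\le n$ may vary, such that $\log\#\T_n=O(b^{\eps n/2})$. Almost surely, for $n$ large, for all $T\in\T_n$ and all $\theta\in[1,b^{n^2}]$,
\[
\sum_{Q\in T,\ Q\ \theta\text{-light}}w_Q\le\theta b^{\eps n}.
\]
\end{proposition}

\begin{proof}
Fix $T$ and $\theta$. For $m\le j\le n$, let $G_j$ be the set of points at which $\Pi_{m,i}\le\theta b^{(i-m)\ell}$ for all $m<i\le j$, and let
\[
M_j=\int_{G_j}\Pi_{m,j}\,{\rm d}\eta_T.
\]
Add a last term $M_{n+1}=\sum_{Q\in T}w'_Q\mathbf 1_{\{w'_Q\le\theta\}}$, where $w'_Q=Z_Q\int_{Q\cap G_n}\Pi_{m,n}\,{\rm d}\eta_T$. It dominates the sum to be estimated.

The sequence $(M_j)_{m\le j\le n+1}$ is a supermartingale, and $M_m\le A$. For $j\le n$, split the integral along $\D_j$. By \eqref{frostman} and the definition of $G_j$, this shows that $M_j$ is an $A\theta$-sum conditionally on $\F_{j-1}$. The same is true of $M_{n+1}$ conditionally on $\F_n$. By Lemma~\ref{conc}(2),
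\[
\PP\big(M_{n+1}\ge2A+\theta b^{3\eps n/4}\big)\le\exp\Big(-\frac{b^{3\eps n/4}}{2RA(n+1)}\Big).
\]
This is summable over $n$, $T\in\T_n$ and $\theta\in\{1,b,\dots,b^{n^2}\}$. For general $\theta$, round $\theta$ up to a power of $b$, and note that $2A+b\theta b^{3\eps n/4}\le\theta b^{\eps n}$ for $n$ large.
\end{proof}

\subsection{The lower estimate}

\begin{proposition}\label{lowertube}
Fix $\ell$, $A$, $\eps>0$, $\sigma\in(0,1]$ and $a\in\R^p$ with $I(a)<\ell$. For each $m$, let $n=\lceil(1+\sigma)m\rceil$, and let $\T_m$ be a deterministic family of at most $b^{O(m)}$ $(m,n,\ell,A)$-tubes, each with at least $m^{-d-1}b^{(n-m)\ell}$ elements. Almost surely, for $m$ large, every $T\in\T_m$ contains at least $b^{(n-m)(\ell-I(a)-\eps)}$ cubes on which
\begin{equation}\label{increment}
|S_n-S_m-(n-m)a|\le\eps(n-m).
\end{equation}
\end{proposition}

\begin{proof}
Take $0<\eps'\le\min(\eps/4,\ell-I(a))$. By the lower bound in Cram\'er's theorem \cite[Theorem 2.2.30]{DZ}, there is an integer $L$ such that
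\[
\rho:=\PP(|S_L(x)-La|<\eps'L)\ge2b^{-L(I(a)+\eps')}.
\]
By Lemma~\ref{reg}(3), there is $\delta\in(0,\sigma)$ such that, almost surely, for $m$ large,
\begin{equation}\label{start}
\sup_\C|S_{m'}-S_m-(m'-m)a|\le\eps\sigma m/4\qquad(m\le m'\le m+\delta m).
\end{equation}
Choose $m_0\in[m+\delta m/2,m+\delta m]$ so that $i_0=(n-m_0)/L$ is an integer, and put $m_i=m_0+iL$. Given $T\in\T_m$, let $B_0$ be the union of its cubes, and for $i<i_0$ let
\[
B_{i+1}=\{x\in B_i:|S_{m_{i+1}}(x)-S_{m_i}(x)-La|<\eps'L\}.
\]
Split $B_{i+1}$ along $\D_{m_i}$. Conditionally on $\F_{m_i}$, we see that $\eta_T(B_{i+1})$ is an $Ab^{-(m_i-m)\ell}$-sum with mean $\rho\,\eta_T(B_i)$. Suppose that $\eta_T(B_i)\ge m^{-d-1}(\rho/2)^i$, which is true for $i=0$. Since $\rho b^{L\ell}/2\ge1$, Lemma~\ref{conc}(1) shows that the same inequality holds for $i+1$, except with conditional probability at most
\[
\exp\big(-\rho\, m^{-d-1}b^{\delta m/2}/(8RA)\big).
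\]
This is summable over $m$, $T$ and $i$. So, almost surely, for $m$ large and all $T$,
\[
\eta_T(B_{i_0})\ge m^{-d-1}b^{-(n-m)(I(a)+\eps')}.
\]
Hence $B_{i_0}$ meets at least $b^{(n-m)(\ell-I(a)-\eps)}$ cubes of $T$. These cubes satisfy \eqref{increment}, by \eqref{start} and Lemma~\ref{reg}(2).
\end{proof}

In what follows, Propositions~\ref{uppertube} and~\ref{lowertube} are applied to countably many deterministic choices of their data. We work on the intersection of the corresponding almost sure events. Only the generation from which an estimate holds may depend on the map, the submanifold or the level.

\section{Proofs of Theorems~\ref{sections} and~\ref{images}}\label{pf12}

\subsection{Upper bounds}
In the next statement we also allow $k=0$, with $F$ constant.

\begin{proposition}\label{count}
With probability 1, the following holds for every $C^{1+}$ submersion $F$ with values in $\R^k$, every $a\in\R^p$ and every $\eps>0$. Put $\ell=d-k$. Then $E(X,a)$ is covered by countably many sets $G$ such that, for $n$ large and all $y\in\R^k$, the set $G\cap F^{-1}(B(y,b^{-n}))$ meets at most $b^{n((\ell-I(a))^++\eps)}$ cubes of $\D_n$.
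\end{proposition}

\begin{proof}
For each $n$, fix $b^{O(n)}$ affine $\ell$-planes such that the trace on $[-1,2]^d$ of any affine $\ell$-plane lies within $b^{-n}$ of one of them. Given an integer $A'$, let $\T_n$ consist of the sets of cubes of $\D_n$ which lie in a given $P\in\D_m$, $m\le n$, and within $A'b^{-n}$ of a given plane of this family. These are $(m,n,\ell,A)$-tubes with $A=A(A',d)$. Apply Proposition~\ref{uppertube} with $Z_Q=1$, for all $A'$, all $q\in\mathbb Q^p$ and all rational $\eps>0$.

Let $s\in(0,1]$ be a H\"older exponent of $DF$, and let $m=\lceil n/(1+s)\rceil$. On a cube $P\in\D_m$, the map $F$ is within $O(b^{-n})$ of an affine map whose singular values are bounded below. So, for $A'$ depending only on $F$, the cubes of $\D_n$ meeting $P\cap F^{-1}(B(y,b^{-n}))$ belong to one tube of $\T_n$.

Put $h=\min(I(a),\ell)$. The continuous function $q\mapsto\langle q|a\rangle-\Lambda(q)$ vanishes at $0$ and has supremum $I(a)$. Hence there is $q\in\mathbb Q^p$ at which it is within $\eps$ of $h$. The set $E(X,a)$ is covered by the sets
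\[
G=\{x:|\langle q|S_j(x)-ja\rangle|\le\eps j+c\ \text{ for all }j\},\qquad c=1,2,\dots
\]
Fix one of them, assumed non-empty. By Lemma~\ref{reg}(2), for $n$ large, on every $Q\in\D_n$ meeting $G$,
\[
|\log_b\Pi_{m,j}-(j-m)h|\le4\eps n\qquad(m\le j\le n).
\]
Such a cube is $b^{4\eps n}$-light, and $w_Q\ge b^{-(n-m)(\ell-h)-4\eps n}$. So a tube of $\T_n$ with this value of $m$ contains at most $b^{(n-m)(\ell-h)+9\eps n}$ of them.

Let $c_n$ be the maximum over $y$ of the number of cubes of $\D_n$ meeting $G\cap F^{-1}(B(y,b^{-n}))$. We have proved that $c_n\le c_m\,b^{(n-m)(\ell-h)+9\eps n}$. Therefore $u=\limsup n^{-1}\log_bc_n\in[0,d]$ satisfies
\[
u\le\frac{u+s(\ell-h)}{1+s}+9\eps,\quad\text{that is,}\quad u\le\ell-h+\frac{9\eps(1+s)}s.
\]
Since $\eps$ is arbitrary, the proposition follows.
\end{proof}

Up to a permutation of coordinates, a $C^{1+}$ submanifold of dimension $\ell<d$ is locally the graph of a $C^{1+}$ function $g$, which we may extend to $\R^\ell$. It is thus covered by countably many zero sets of submersions $(x',x'')\mapsto x''-g(x')$. Proposition~\ref{count}, with $k=0$ if $\ell=d$, gives $\dim_P(E(X,a)\cap\Sigma)\le(\ell-I(a))^+$.

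Next, Lemma~\ref{reg}(1) and the Borel--Cantelli lemma give
\[
\limsup_n n^{-1}\sup_\C\langle q|S_n\rangle\le\Lambda(q)+d\qquad(q\in\mathbb Q^p).
\]
So $E(X,a)=\emptyset$ if $I(a)>d$.

Finally, suppose that $I(a)\ge d-k$ and $B\subset E(X,a)$, and let $G$ be as in Proposition~\ref{count}. A covering of $F(B)$ by small balls of radii $b^{-n_i}$ yields a covering of $B\cap G$ by at most $b^{\eps n_i}$ cubes of $\D_{n_i}$ for each $i$. Hence $\dim_HB\le\dim_HF(B)+\eps$. As $F$ is Lipschitz, this proves Theorem~\ref{images}(2).

\subsection{Lower bounds}

\begin{proposition}\label{moran}
With probability 1, for every non-empty $C^{1+}$ submanifold $\Sigma\subset(0,1)^d$ of dimension $\ell\ge1$ and every $a$ with $I(a)\le\ell$, there is a probability measure $\nu$ on a compact set $K\subset\Sigma$ such that $S_n/n\to a$ uniformly on $K$ and
\[
\max_{Q\in\D_n}\nu(Q)\le b^{-n(\ell-I(a)-o(1))}.
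\]
\end{proposition}

By the mass distribution principle, this completes the proof of Theorem~\ref{sections}. Applied to the fibres $F^{-1}(y)\cap(0,1)^d$, $y\in V_F$, it also gives Theorem~\ref{images}(1).

\begin{proof}
The walk may jump across the faces of the cubes, so we need cubes which $\Sigma$ crosses away from these faces.

After a permutation of coordinates, $\Sigma$ contains $\varphi(\overline U)$, where $U$ is a $b$-adic cube of $\R^\ell$ and $\varphi(u)=(u,g(u))$ has an $s$-H\"older derivative, $0<s\le1$. Shrinking $U$ once for each coordinate, we may assume that each $\varphi_i$ either is constant or has a nowhere vanishing gradient on $\overline U$. Let $H\supset\{1,\dots,\ell\}$ be the set of indices of the second kind, and let the integer $A'$ be a Lipschitz constant of $\varphi$.

Say that a map $\psi$ \emph{$c$-crosses} $Q\in\D_n$ if there is $u$ such that $\psi(u)\in Q$ and $\operatorname{dist}(\psi_i(u),b^{-n}\Z)\ge cb^{-n}/n$ for all $i\in H$. Say that $Q\subset P$ is \emph{interior} to $P$ if, for each $i\in H$, the closure of the $i$th side of $Q$ lies in the interior of the $i$th side of $P$.

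\smallskip\noindent
\emph{Step 1: a deterministic family of tubes.} Fix a rational $\sigma\in(0,s)$ and let $n=\lceil(1+\sigma)m\rceil$. We claim that there are families $\T_m$ as in Proposition~\ref{lowertube}, depending only on $\ell$, $\sigma$ and $A'$, with the following property. For $m$ large, if $\varphi$ $1$-crosses $P\in\D_m$, then there is $T\in\T_m$ whose cubes are all interior to $P$ and $1$-crossed by $\varphi$.

Suppose that $\varphi$ $1$-crosses $P$ at $u_0$. For $m$ large, the projection $P'$ of $P$ on $\R^\ell$ lies in $U$. Let $B\subset P'$ be the ball of centre $u_0$ and radius $r=b^{-m}/(2A'm)$. Every cube of $\D_n$ meeting $\varphi(B)$ is interior to $P$. For $i\in H$, the derivative of $\varphi_i$ in the direction of $\nabla\varphi_i(u_0)$ is bounded above and below on $B$ by positive constants. On each chord of $B$ in this direction, the set where $\varphi_i$ is within $3b^{-n}/n$ of $b^{-n}\Z$ has length $O(r/n)$, because $rb^n\to\infty$. So, for $m$ large, at least half of the points of $B$ avoid these sets for all $i\in H$. A cube of $\D_n$ contains $\varphi(u)$ for a set of $u$ of measure at most $b^{-n\ell}$. It follows that $\varphi$ $3$-crosses at least $m^{-d-1}b^{(n-m)\ell}$ cubes of $\D_n$ interior to $P$.

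Let $\psi$ be the affine tangent map of $\varphi$ at $u_0$, with all its coefficients rounded down to multiples of $b^{-2n}$. Since $\sigma<s$, we have $|\psi-\varphi|\le b^{-n}/n$ on $P'$ for $m$ large. For $i\notin H$, the constants $\psi_i$ and $\varphi_i$ lie in the same half-open interval of generation $n$. Let $T$ be the set of cubes of $\D_n$ interior to $P$ and $2$-crossed by $\psi$. It contains the cubes found above, and all its cubes are $1$-crossed by $\varphi$. Since they meet an affine $\ell$-plane, $T$ is an $(m,n,\ell,A)$-tube with $A=A(d)$. Finally, $T$ is determined by $P$, $H$, $\psi$ and the permutation, which leaves $b^{O(m)}$ possibilities. Taking for $\T_m$ those which have enough elements proves the claim.

The same estimate on chords, in a fixed small ball, shows that $\varphi$ $1$-crosses some cube of $\D_m$ for every large $m$.

\smallskip\noindent
\emph{Step 2: concatenation.} Fix a countable set $\mathcal A\subset\{I<\infty\}$ such that $\{(a,I(a)):a\in\mathcal A\}$ is dense in the graph of $I$ over $\{I<\infty\}$. By convexity, $I((1-u)a+u\bar a)\le(1-u)I(a)$ for $0<u<1$. So we can find $a_t\in\mathcal A$ with $a_t\to a$, $I(a_t)<\ell$ and $\limsup_tI(a_t)\le I(a)$.

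For each integer $t>1/s$, Step 1 and Proposition~\ref{lowertube}, with $\eps=\sigma=1/t$ and level $a_t$, apply at all generations beyond some $m(t)$. Start from a $1$-crossed cube of a large generation $m_1$, and set $m_{i+1}=\lceil(1+1/t_i)m_i\rceil$, where $t_i\to\infty$ so slowly that $m_i\ge m(t_i)$. In each retained cube of generation $m_i$, retain exactly
\[
\big\lceil b^{(m_{i+1}-m_i)(\ell-I(a_{t_i})-1/t_i)}\big\rceil
\]
cubes of generation $m_{i+1}$ which are interior to it, are $1$-crossed by $\varphi$, and satisfy \eqref{increment} for $a_{t_i}$ and $\eps=1/t_i$.

A nested sequence of retained cubes shrinks to a point of $\varphi(\overline U)$. This point belongs to each of these half-open cubes: use interiority for $i\in H$, and the constancy of $\varphi_i$ for $i\notin H$. Let $K$ be the compact set of such points, and let $\nu$ divide the mass equally at each step. Along the sequence $(m_i)$, both conclusions follow by summing over the steps. They extend to all $n$ because $m_{i+1}/m_i\to1$, using Lemma~\ref{reg}(3) for the first one.
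\end{proof}

\section{Proof of Proposition~\ref{sharp}}\label{pfsharp}

Write points as $(u,v)\in\R^\ell\times\R^{d-\ell}$. The \emph{floor} of $P\in\D_m$ at generation $n$ is the set of its subcubes in $\D_n$ whose last $d-\ell$ coordinates are minimal. It is an $(m,n,\ell,1)$-tube with $b^{(n-m)\ell}$ elements.

We build a Cantor set in cycles. A cycle starts at a generation $m$ and has an integer parameter $t$. It applies Proposition~\ref{lowertube} three times, with $\eps=1/t$, in every retained cube.
\begin{enumerate}
\item With $\sigma=\lambda/t$ and level $\bar a$, applied to the floor, we reach a generation $n_1$. We keep $\lceil2^{-\ell}b^{(n_1-m)(\ell-1/t)}\rceil$ of the cubes obtained, at mutual distances at least $b^{-n_1}$ in the variable $u$.
\item With $\sigma=1/t^2$ and level $\bar a$, applied to the floor of each of these, we reach a generation $n_2$, and keep one cube in each.
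\item With $\sigma=(1-\lambda)/t$, level $a'$ and $d$ in place of $\ell$, applied to the subcubes whose closure lies in the interior of the current cube, we again keep one cube in each.
\end{enumerate}
Let $t\to\infty$ so slowly that these applications are legitimate and $t^3\le m$. The three steps occupy proportions of a cycle tending to $\lambda$, $0$ and $1-\lambda$. As in the preceding proof, we get a compact set $K\subset E(X,a)\cap(0,1)^d$ with $\dim_HK\ge\lambda\ell$.

Two distinct points $(u,v)$ and $(u',v')$ of $K$ are first separated in step (1) of some cycle. Both lie on the floor, at generation $n_2$, of the cube from which this cycle starts. Hence
\[
|u-u'|\ge b^{-n_1},\qquad|v-v'|\le\sqrt d\,b^{-n_2},
\]
and $n_2-n_1\to\infty$ along the cycles. So $K$ is the graph of a function $g$ on a compact subset of $\R^\ell$, and $|g(u)-g(u')|=o(|u-u'|)$ uniformly as $|u-u'|\to0$. By Whitney's extension theorem \cite{W}, $g$ extends to a $C^1$ function on $\R^\ell$. Take for $\Sigma$ the part of its graph in $(0,1)^d$. \qed

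\section{Proof of Theorem~\ref{spectrum}}\label{pf3}

We now assume \eqref{nondeg}, fix $k$, and put $\ell=d-k$. The maximum in \eqref{fk} is attained at some $q_k\in(0,1]$, since $\tau(0)+k<0$. Thus
\begin{equation}\label{qk}
q_k\alpha_k=\tau(q_k)+k=q_kd-\Lambda(q_k)-\ell.
\end{equation}
The derivative of $(\tau(q)+k)/q$ has the sign of $\ell-I(\Lambda'(q))$. So $a_*=\Lambda'(q_k)$ satisfies $I(a_*)\le\ell$, with equality if $q_k<1$. If $q_k<1$, then $\alpha_k=\tau'(q_k)=d-a_*$. If $q_k=1$, then $\alpha_k=k$ and $I(a_*)=a_*$. In both cases
\begin{equation}\label{astar}
\alpha_k=d-a_*-(\ell-I(a_*)).
\end{equation}

By concavity $\alpha_k<\tau'(0)$, and by \eqref{qk}, $\tau^*(\alpha)\le k-q_k(\alpha_k-\alpha)$. In particular $\tau^*<k$ on $(-\infty,\alpha_k)$. Since $\tau^*$ is concave and $\tau^*(\tau'(0))=d$, it is strictly increasing on the part of $(-\infty,\alpha_k]$ where it is finite.

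Let $J=(0,1]\cup\{q>1:\tau(q)>0\}$. If $\tau$ vanishes at some $\bar q>1$, it decreases beyond $\bar q$. Therefore
\begin{equation}\label{infJ}
\tau^*(\alpha)=\inf_{q\in J\cap\mathbb Q}(q\alpha-\tau(q))\qquad(0\le\alpha\le\alpha_k).
\end{equation}

\subsection{The masses of the cubes}
For $P\in\D_m$, let $Y_P$ be the limit of the martingale
\[
Y_{P,n}=b^{md}\int_Pb^{S_n-S_m}\,{\rm d}x,\qquad n\ge m.
\]
By Fatou's lemma, $\E\mu$ is at most Lebesgue measure, so $\mu$ almost surely charges no face of a $b$-adic cube. Consequently
\begin{equation}\label{mass}
b^{-md}\,Y_P\inf_Pb^{S_m}\le\mu(P)\le b^{-md}\,Y_P\sup_Pb^{S_m}.
\end{equation}
The next lemma is classical in models (i) and (ii). We give a proof under (A1)--(A3).

\begin{lemma}\label{cubes}
\begin{enumerate}
\item $\E Y_P=1$, and $\sup_P\E Y_P^q<\infty$ for $q\in J$.
\item Almost surely, for every $\eps>0$, for $n$ large, all $j\le n$, $P\in\D_j$ and $x\in P$,
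\[
b^{-\eps n}\le\frac{\mu(P)}{b^{S_j(x)-jd}\,Y_P}\le b^{\eps n}\quad\text{and}\quad\mu(P)\ge b^{-\eps n}\,b^{S_j(x)-jd}.
\]
\item Almost surely, for $q\in J\cap\mathbb Q$, $\sum_{Q\in\D_n}\mu(Q)^q\le b^{-n(\tau(q)-o(1))}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $1<q<q'$ with $\tau(q')>0$, let $\delta>0$ be small, and let $t>4$. By Lemma~\ref{reg}(1), the probability that $b^{S_j-S_m}$ exceeds $\theta_j=t^{1-\delta}b^{(j-m)(d-\delta)}$ somewhere on $P$, for some $j>m$, is at most
\[
Ct^{-q'(1-\delta)}\sum_{i\ge1}b^{-i(\tau(q')-\delta(1+q'))}.
\]
Outside this event, $Y_{P,n}=M_n$, where $M_j$ is defined like $Y_{P,j}$ but with the integral restricted to the points at which $b^{S_i-S_m}\le\theta_i$ for $m<i\le j$. Lemma~\ref{conc}(2) applies with $\Delta_j=t^{1-\delta}b^{-\delta(j-m)}$, and gives $\PP(M_n\ge t)\le e^{-ct^\delta}$. For $\delta$ small, the $Y_{P,n}$ are thus uniformly bounded in $L^q$. Such $q$ exist since $\tau(1)=0<\tau'(1)$, so $\E Y_P=1$.

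(2) By (1) and H\"older's inequality, $\PP(Y_P\ge1/2)\ge c>0$ for all $P$. Take $\delta>0$ and $m=n+\lfloor\delta n\rfloor$. A cube $Q\in\D_n$ has at least $b^{(m-n)d}/R$ subcubes $P\in\D_m$ of one colour, and their $Y_P$ are independent. So, almost surely, for $n$ large, every $Q\in\D_n$ has a subcube with $Y_P\ge1/2$, and then
\[
Y_Q\ge\tfrac12b^{-\delta nd}\inf_Qb^{S_m-S_n}.
\]
By Lemma~\ref{reg}(3) with $\delta$ small, $\min_{Q\in\D_n}Y_Q\ge b^{-o(n)}$. In particular all the $Y_P$ are positive. We conclude by \eqref{mass} and Lemma~\ref{reg}(2).

(3) As $Y_Q$ is independent of $\F_n$ for $Q\in\D_n$, point (1), \eqref{mass} and Lemma~\ref{reg}(1) bound the expectation of the sum by $Cb^{-n(\tau(q)-\delta)}$, for every $\delta>0$.
\end{proof}

\subsection{A heavy tube contains a heavy cube}

\begin{proposition}\label{heavy}
With probability 1, for every $C^\infty$ submersion $F$ with values in $\R^k$ and every $\eps>0$, for $n$ large and all $y\in\R^k$,
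\[
F_*\mu\big(B(y,b^{-n})\big)\le b^{\eps n}\max_{0\le j\le n}N_j(y)\,b^{-(n-j)\alpha_k}.
\]
\end{proposition}

\begin{proof}
Fix a rational $\eps>0$, an integer $r>\max(2,4d/\eps)$ and an integer $A'$. Let $\mathcal G$ be the set of $C^r$ maps $\Phi:[0,1]^d\to\R^k$ whose derivatives of orders $0$ to $r$ are bounded by $A'$, and whose differential has all its $k$ singular values at least $1/A'$. Round the Taylor coefficients of order less than $r$ at the points of a grid of mesh a small multiple of $b^{-n/r}$. This splits $\mathcal G$ into $\exp(O(nb^{nd/r}))$ classes of uniform diameter at most $b^{-n}$. Choose one $\Phi$ in each class, and let $T(\Phi)$ be the set of cubes of $\D_n$ meeting $\{|\Phi|\le2b^{-n}\}$.

These sets are $(0,n,\ell,A)$-tubes, with $A$ independent of $n$. Indeed, $[0,1]^d$ splits into a bounded number of cubes, on each of which $\Phi$ is uniformly bi-Lipschitz along the translates of some coordinate $k$-plane. By Fubini's theorem, the set $\{|\Phi|\le Cb^{-n}\}$ has volume $O(b^{-nk-j\ell})$ in any cube of $\D_j$. We may therefore apply Proposition~\ref{uppertube} to these tubes, with $q=q_k$ and $Z_Q=Y_Q^q$. Note that $\E Z_Q\le1$, since $q\le1$.

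Now let $F$ be a $C^\infty$ submersion. There is $A'$ such that $F-y\in\mathcal G$ for all $y$ within distance $1$ of $F(\C)$. Let $T_n(y)$ be the set of cubes of $\D_n$ meeting $F^{-1}(B(y,b^{-n}))$, which we may assume non-empty. It is contained in one of the tubes $T(\Phi)$. Put
\[
W=\max_{0\le j\le n}N_j(y)b^{j\alpha_k},\qquad\theta=(b^{\eps n}W)^q.
\]
Since $\mu(\C)\le W\le\mu(\C)b^{n\alpha_k}$, we have $\theta\in[1,b^{n^2}]$ for $n$ large.

Let $Q\in T_n(y)$. Its ancestor in $\D_j$ has mass at most $N_j(y)\le Wb^{-j\alpha_k}$. By Lemma~\ref{cubes}(2) and \eqref{qk}, on $Q$ we have
\[
\Pi_{0,j}\le\big(b^{\eps n}Wb^{j(d-\alpha_k)}\big)^qb^{-j\Lambda(q)}=\theta b^{j\ell}\qquad(j\le n),
\]
and for the same reasons
\[
\big(b^{-\eps n}b^{n\alpha_k}\mu(Q)\big)^q\le w_Q\le\big(b^{\eps n}b^{n\alpha_k}\mu(Q)\big)^q\le\theta.
\]
So every cube of $T_n(y)$ is $\theta$-light, and Proposition~\ref{uppertube} yields
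\[
\sum_{Q\in T_n(y)}\big(b^{n\alpha_k}\mu(Q)\big)^q\le b^{3\eps n}W^q.
\]
Each $b^{n\alpha_k}\mu(Q)$ is at most $W$, and $q\le1$. Hence $\sum_{Q\in T_n(y)}b^{n\alpha_k}\mu(Q)\le b^{3\eps n}W$, which is the claim with $3\eps$ in place of $\eps$.
\end{proof}

\subsection{The local dimension at every point}
Let $y\in V_F$. Below, $C$ is a constant depending on $F$. Apply Proposition~\ref{moran} to the fibre $F^{-1}(y)\cap(0,1)^d$ and the level $a_*$. The resulting set $K$ meets at least $b^{n(\ell-I(a_*)-o(1))}$ cubes of $\D_n$. By Lemma~\ref{cubes}(2), each has mass at least $b^{n(a_*-d-o(1))}$, and $F$ maps each into $B(y,Cb^{-n})$. By \eqref{astar}, $\overline d_F(y)\le\alpha_k$.

Let $\beta(y)=\liminf_n(-\log_bN_n(y))/n$. Since
\begin{equation}\label{trivial}
N_n(y)\le F_*\mu(B(y,Cb^{-n})),
\end{equation}
we have $\underline d_F(y)\le\min(\alpha_k,\beta(y))$. Conversely, if $\beta<\min(\alpha_k,\beta(y))$, then $N_j(y)=O(b^{-j\beta})$, and the maximum in Proposition~\ref{heavy} is $O(b^{-n\beta})$. So $\underline d_F(y)\ge\beta$. This proves Theorem~\ref{spectrum}(1).

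\subsection{Upper bounds for the dimensions of the level sets}
Let $0\le\alpha<\alpha_k$, $q\in J\cap\mathbb Q$ and $\eps>0$. If $\underline d_F(y)\le\alpha$, then by part (1), for infinitely many $n$, the point $y$ lies within $b^{-n}$ of $F(Q)$ for some $Q\in\D_n$ with $\mu(Q)\ge b^{-n(\alpha+\eps)}$. By Lemma~\ref{cubes}(3), there are at most $b^{n(q(\alpha+\eps)-\tau(q)+o(1))}$ such cubes. The usual covering argument and \eqref{infJ} give
\begin{equation}\label{upperdim}
\dim_H\{y\in V_F:\underline d_F(y)\le\alpha\}\le\tau^*(\alpha),
\end{equation}
the set being empty if $\tau^*(\alpha)<0$.

For the packing dimension, let $y\in E_F(\alpha)$. By Proposition~\ref{heavy}, for \emph{every} large $n$ there is $j\le n$ with
\[
N_j(y)\,b^{-(n-j)\alpha_k}\ge b^{-n(\alpha+2\eps)}.
\]
On the other hand, \eqref{trivial} gives $N_j(y)\le b^{\eps n-j\alpha}$ for $n$ large and all $j\le n$. Hence $n-j\le3\eps n/(\alpha_k-\alpha)$. For each such $j$, Lemma~\ref{cubes}(3) bounds the number of cubes of $\D_j$ of mass at least $b^{-n(\alpha+2\eps)}$ by $b^{n(q\alpha-\tau(q)+O(\eps))}$. Thus $E_F(\alpha)$ is a countable union of sets which, for every large $n$, are covered by $b^{n(q\alpha-\tau(q)+O(\eps))}$ balls of radius $b^{-n(1-O(\eps))}$. By \eqref{infJ}, $\dim_PE_F(\alpha)\le\tau^*(\alpha)$.

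\subsection{Lower bounds for the dimensions of the level sets}
By \eqref{upperdim}, the set $\{\underline d_F<\alpha_k\}$ is a countable union of sets of dimension less than $k$, so it is Lebesgue negligible. By part (1), the rest of $V_F$ is $E_F(\alpha_k)$, and the level sets are empty for $\alpha>\alpha_k$.

It remains to treat $\alpha\in[\alpha_{\min},\alpha_k)$. Put $a=d-\alpha$, so that $d-I(a)=\tau^*(\alpha)\in[0,k)$. Let $K\subset E(X,a)$ and $\nu$ be given by Proposition~\ref{moran} for $\Sigma=(0,1)^d$. By Lemma~\ref{cubes}(2) and \eqref{trivial}, $\overline d_F\le\alpha$ on $F(K)$.

The measure $\nu$ vanishes on sets of Hausdorff dimension less than $\tau^*(\alpha)$. By Theorem~\ref{images}(2), so does $F_*\nu$. Since $\tau^*$ is strictly increasing, \eqref{upperdim} shows that $\{\underline d_F<\alpha\}$ is a countable union of such sets. Therefore $F_*\nu$ is carried by $E_F(\alpha)$. This set is thus non-empty and has Hausdorff dimension at least $\tau^*(\alpha)$. The proof of Theorem~\ref{spectrum} is complete. \qed

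\section{Proof of Corollary~\ref{formalism}}\label{pfcor}

Fix $q\ge0$ and let $\omega=\inf_\alpha(q\alpha-f_k(\alpha))$. Suppose that $f_k(\alpha)\ge0$. The set $E_F(\alpha)$ has a subset of Hausdorff dimension at least $f_k(\alpha)-\eps$ on which $F_*\mu(B(y,b^{-n}))\ge b^{-n(\alpha+\eps)}$ for all $n$ beyond a fixed generation. For $n$ large, this subset meets at least $b^{n(f_k(\alpha)-2\eps)}$ cubes of generation $n$. Optimising in $\alpha$, the sum in \eqref{Lq} is at least $b^{-n(\omega+o(1))}$.

For the converse, recall that $\tau^*(\alpha_k)\le k$ and $\tau^*(0)<0$. By Lemma~\ref{cubes}(3) and \eqref{infJ}, for $0\le\beta\le\alpha_k$ and $j$ large, at most $b^{j(f_k(\beta)+\eps)}$ cubes of $\D_j$ have mass at least $b^{-j\beta}$. A fine subdivision of $[0,\alpha_k]$ then gives
\[
\sum_{Q\in\D_j,\ \mu(Q)>b^{-j\alpha_k}}\mu(Q)^q\le b^{-j(\omega-o(1))}.
\]
Cover $F(\C)$ by $O(b^{nk})$ balls $B(y,b^{-n})$ centred on a grid. A cube of $\D_j$ enters the definition of $N_j(y)$ for $O(b^{(n-j)k})$ of the centres. Since $k-q\alpha_k\le-\omega$, Proposition~\ref{heavy} bounds the sum in \eqref{Lq} by
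\[
b^{o(n)}\sum_{j=0}^nb^{(n-j)(k-q\alpha_k)}\big(b^{j(k-q\alpha_k)}+b^{-j\omega}\big)\le b^{-n(\omega-o(1))}.
\]
Hence $\tau_F(q)=\omega$.

It follows that $\alpha\mapsto\inf_{q\ge0}(q\alpha-\tau_F(q))$ is the least concave, non-decreasing, upper semicontinuous majorant of $f_k$. If $D\le k$, then $\alpha_k=\tau'(q_k)$ and $\tau^*(\alpha_k)=k$, so $f_k$ equals this majorant on $(-\infty,\alpha_k]$. The same is true if $D>k$ and $\alpha_{\min}\ge k$, since $f_k$ is then finite only at $k$. Under \eqref{gap}, we have $\alpha_k=k$ and $\tau^*(k)<k$, because $\tau^*(\alpha)=\alpha$ only for $\alpha=D$. So $f_k\le\tau^*(k)<k$ to the left of $k$, whereas the majorant lies above the chord from $(\alpha_{\min},0)$ to $(k,k)$. \qed

\section{Possible relaxation of the assumptions}\label{relax}

Theorem~\ref{spectrum} and Corollary~\ref{formalism} are unaffected if $\mu$ is multiplied by a positive continuous function on $[0,1]^d$. They therefore hold for the subcritical chaos of any Gaussian field with covariance $\log(1/|x-x'|)+g(x,x')$, where $g$ is smooth near $[0,1]^d\times[0,1]^d$. This includes the planar Gaussian free field. Indeed, the covariance of $\sum_j\Gamma_j$ has this form. By \cite[Theorem A]{JSW}, two such fields can be coupled so that they differ on the cube by a H\"older continuous function. Their chaos measures, being limits of the mollified approximations \cite{Ber}, then differ by a positive continuous density.

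The proof of Proposition~\ref{heavy} gives its conclusion with a fixed $\eps$ for maps of class $C^r$ with $r$ large in terms of $\eps$. We do not know the least regularity under which Theorem~\ref{spectrum}(2) holds exactly. Our results also leave aside weights that may vanish, and the case, allowed in \cite{BF}, in which the law of $X_Q$ depends on the position of $Q$ among its siblings. In the latter case the $L^q$-spectra of \cite{BF} involve the projection of $\E\mu$, so one cannot expect an answer that depends only on the rank of the map.

\end{document}
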